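\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\KL}[2]{\mathsf{KL}\big(#1\,\|\,#2\big)}
\newcommand{\Gap}{\mathsf{DualGap}}
\newcommand{\Dist}{\mathsf{Dist}}
\newcommand{\poly}{\mathrm{poly}}

\title{Optimal Dimension-Free Policy Optimization for\\ Competitive Games with Imperfect Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
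Multiplicative updates solve zero-sum matrix games and Markov games in a number of iterations that hardly depends on the size of the game. When the players hold private information, the known fast rates grow polynomially with the number of information sets. We show that this growth can be avoided, and we determine what replaces it. For two-player zero-sum games with $H$ steps, perfect recall and at most $A$ actions per decision, we give a symmetric single-loop method that finds an $\epsilon$-Nash equilibrium in $O(\log A)^H/\epsilon$ iterations, for any number of states and observations. With entropy regularization, its last iterate converges to the quantal response equilibrium at a dimension-free linear rate. We also prove a lower bound for all deterministic first-order methods. For every fixed $H$, the two bounds identify the optimal dimension-free iteration complexity as $\Theta((\log A)^H/\epsilon)$. As a consequence of the upper bound, refereed games with any constant number of rounds capture exactly $\mathsf{PSPACE}$.
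\end{abstract}

\noindent\textbf{Keywords:} extensive-form game, partially observable Markov game, entropy regularization, last-iterate convergence, multiplicative updates, oracle complexity

\section{Introduction}

In many competitive problems, from card games to security and negotiation, the players act repeatedly and each sees only part of what has happened. The number of situations in which a player must decide is then very large. Equilibria are computed by first-order methods that pass over the game once per iteration, so a basic question is whether the number of passes must also grow with the game.

This paper studies that question for two-player zero-sum games. We look for symmetric multiplicative updates whose convergence rate is \emph{dimension-free}: it may depend on the horizon and polylogarithmically on the number of actions, but not on the number of states, observations or information sets.

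\subsection{Dimension-free convergence in competitive games}

Cen, Wei and Chi \cite{CWC} obtained such rates for matrix games and for Markov games with an observed state. Their entropy-regularized methods converge linearly to the quantal response equilibrium (QRE), and reach an $\epsilon$-Nash equilibrium (NE) in $\widetilde O(1/\epsilon)$ iterations. For Markov games, they solve one matrix game per state inside value iteration.

Private information removes this decomposition. The best action at an information set depends on the player's beliefs, and the beliefs depend on how the opponent played earlier. The standard fast methods therefore use a single regularizer over the player's whole decision tree. With $S$ possible observations in each of $H$ steps, the best resulting bounds are of order $S^H\log A/\epsilon$ \cite{FLLK,FKF}. Polynomial dependence on $S$ is unavoidable for regret against an arbitrary adversary \cite{FKF}. We show that it is not needed for computing an equilibrium.

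\subsection{Our contributions}

Let $L=\max\{1,\log A\}$ and $\Lambda=(c_0L)^H$, where $c_0$ is an absolute constant. The model is given in Section~\ref{sec:model}, and Table~\ref{tab} compares our bounds with earlier ones.

\begin{itemize}
\item \emph{Dimension-free convergence to NE.} We propose an optimistic multiplicative method in which the two players share one regularizer, evaluated along the trajectory of play. Its average iterate has duality gap at most $27\Lambda/T$ after $T$ iterations. No assumption on uniqueness, reachability or concentrability is needed.

\item \emph{Last-iterate linear convergence to QRE.} With regularization parameter $\tau$, the last iterate converges at the rate $(1-\tau/(67\Lambda))^t$. This also gives a last-iterate $\epsilon$-NE in $\widetilde O(H^2\Lambda/\epsilon)$ iterations.

\item \emph{A matching lower bound.} Every deterministic first-order method with a dimension-free guarantee needs $\Omega(\log A/\log(16H))^H/\epsilon$ iterations. Both the exponent $H$ and the factor $1/\epsilon$ in our upper bound are therefore optimal.

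\item \emph{Refereed games with constantly many rounds.} Feige and Kilian \cite{FK} showed that refereed games capture $\mathsf{PSPACE}$ with one round and $\mathsf{EXP}$ with polynomially many rounds. To our knowledge, the case of a larger constant number of rounds has remained open (see \cite{GW}). We show that the answer is $\mathsf{PSPACE}$.
\end{itemize}

\begin{table}[t]
\centering
\begin{tabular}{lccc}
\toprule
Method & Private information & Iterations for $\epsilon$-NE & Dimension-free\\
\midrule
Policy extragradient \cite{CWC} & no & $\widetilde O(\poly(H)/\epsilon)$ & yes\\
Counterfactual regret \cite{ZJBP} & yes & $(SA)^{O(H)}/\epsilon^2$ & no\\
Dilated entropy \cite{FLLK,FKF} & yes & $O(S^H\log A/\epsilon)$ & no\\
\textbf{This work} & yes & $O(\log A)^H/\epsilon$ & yes\\
\midrule
\textbf{Lower bound (this work)} & yes & $\Omega(\log A/\log(16H))^H/\epsilon$ & \\
\bottomrule
\end{tabular}
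\caption{Iteration bounds for zero-sum games with total payoff in $[0,1]$ and $S\ge2$ observations per step. In the first row, $H$ is the effective horizon of a discounted game.}
\label{tab}
\end{table}

\subsection{Related works}

\paragraph{Extensive-form games.} Rates of order $1/T$ were obtained with dilated regularizers in \cite{HGPS}, and their dependence on the tree was improved in \cite{KWKS,FLLK,FKF}. Last-iterate guarantees with game-dependent constants appear in \cite{LKL,LOYZ,Sokota}. Regularizers weighted by the opponent's reach probability were used in \cite{Perolat,LFO}, without dimension-free rates. Decomposition methods \cite{BJB} solve a subgame for each iterate of the earlier moves. We expect that nesting this idea at every step also removes the dependence on $S$, which would suffice for the application to refereed games. Its cost, however, multiplies across steps to roughly $\epsilon^{-2H}$.

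\paragraph{Joint regularization.} Our update is a form of optimistic follow-the-regularized-leader \cite{RS,SALS}. The closest precedent for our regularizer is Sherman's area convexity \cite{Sherman} (see also \cite{JT}). There, one player's regularizer is weighted by the other player's strategy in order to solve box--simplex games, which are a special case of two-step games. We carry this idea to general games in which each player's weights depend on the other. The analysis uses the cut-and-paste identity for Hellinger distance from communication complexity \cite{BJKS}.

\paragraph{Oracle complexity.} Matrix games need $\widetilde\Theta(\epsilon^{-2/3})$ matrix--vector products \cite{KOS,KS,WF}. Packing and covering programs need $\widetilde\Theta(1/\epsilon)$ products for deterministic methods \cite{DK}. Our hard game adapts the disagreement search of Feige and Kilian \cite{FK} and combines it with a resisting oracle.

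\subsection{Notation}

For a distribution $p$ on a finite set, $\Ent(p)$ is its Shannon entropy and $K(p)$ is its Kullback--Leibler divergence from the uniform distribution. Thus $\Ent(p),K(p)\in[0,L]$ on sets of size at most $A$. Square roots and products of vectors are entrywise, and $\|\cdot\|$ is the Euclidean norm. The Bregman divergence of a convex function $\chi$ is $D_\chi(p,q)=\chi(p)-\chi(q)-\langle\nabla\chi(q),p-q\rangle$. The notation $\widetilde O$ hides fixed powers of logarithms.

\section{Zero-sum games with imperfect information}

The proofs for this section are in Appendix~\ref{app:upper}.

\subsection{Background and problem formulation}\label{sec:model}

\paragraph{The game.} At each step $h=1,\dots,H$, nature draws a state $s_h$ from a finite set, with a law that may depend on the whole past. The history at that moment is $\omega_h=(s_1,a_1,b_1,\dots,s_h)$. Each player receives a private observation, which is a function of $s_h$. The \emph{information state} $I_h$ of player~1 lists its observations and its own earlier actions, and $J_h$ is defined likewise for player~2. The players then choose $a_h$ and $b_h$ simultaneously. The available actions may depend on the information state, and there are at most $A$ of them. After a final draw $s_{H+1}$, player~2 pays $u(\omega_{H+1})\in[0,1]$ to player~1.

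This model contains finite-horizon partially observable Markov games. It also contains every perfect-recall extensive-form game in which each information set lies at a single depth.

A policy $\mu$ of player~1 assigns a distribution $\mu(I)=\mu(\cdot|I)$ to each information state. We write $\nu$ for a policy of player~2 and $\zeta=(\mu,\nu)$. Information states that no play can reach are ignored. The \emph{realization plan} of $\mu$ is the vector $x$ in which $x(I)$ is the product of the probabilities of the player's own actions in $I$, and $x(I,a)=x(I)\mu(a|I)$. The plan of $\nu$ is denoted by $y$. Plans form a polytope \cite{vS}, and an average of policies always means an average of plans. If $\rho(\omega_h)$ is the product of nature's probabilities along $\omega_h$, the law of play satisfies
\begin{equation}\label{eq:product}
\Pb^{\mu,\nu}(\omega_h)=\rho(\omega_h)\,x(I_h)\,y(J_h).
\end{equation}

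\paragraph{Entropy-regularized game.} For $\tau\ge0$, let
\[
V_\tau(\mu,\nu)=\E^{\mu,\nu}\Big[u+\tau\sum_{h=1}^H\big(\Ent(\mu(I_h))-\Ent(\nu(J_h))\big)\Big].
\]
A pair $\zeta$ is an $\epsilon$-NE if
\[
\Gap(\zeta):=\max_{\mu'}V_0(\mu',\nu)-\min_{\nu'}V_0(\mu,\nu')\le\epsilon .
\]
For $\tau>0$, the function $V_\tau$ has a unique saddle point $\zeta^\star_\tau=(\mu^\star_\tau,\nu^\star_\tau)$ (Lemma~\ref{lem:qre}). Following \cite{MP,CWC}, we call it the QRE. We measure the distance to it by
\[
\Dist_\tau(\zeta)=\KL{\Pb^{\mu,\nu^\star_\tau}}{\Pb^{\zeta^\star_\tau}}+\KL{\Pb^{\mu^\star_\tau,\nu}}{\Pb^{\zeta^\star_\tau}}.
\]
For a matrix game this equals $\KL{\mu}{\mu_\tau^\star}+\KL{\nu}{\nu_\tau^\star}$.

\paragraph{Goal.} We want to compute these equilibria from first-order information. Let $C_h(I,J)$ be the sum of $\rho(\omega_h)$ over the histories with $(I_h,J_h)=(I,J)$. Let $U((I,a),(J,b))$ be the sum of $\rho(\omega_{H+1})u(\omega_{H+1})$ over the histories with $(I_H,a_H,J_H,b_H)=(I,a,J,b)$. We apply each matrix to the matching coordinates of a plan. Then $V_0(\mu,\nu)=x^\top Uy$, and $C_hy$ lists the counterfactual reach probabilities of player~1.

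\begin{definition}[First-order oracle]\label{def:oracle}
A first-order method knows $H$ and the observation and action sets. In each round it uses the earlier answers to choose at most $q$ real vectors for each of $U,C_1,\dots,C_H$ and their transposes, and it receives the exact products. The number $q$ is arbitrary, but does not depend on the number of states or observations.
\end{definition}

\subsection{Proposed method: optimistic updates with a shared regularizer}

\paragraph{Motivation: weights that follow the play.} For a multiplicative update to be stable, the regularization at $I$ should be at least proportional to the counterfactual reach $w(I)=[C_hy](I)$. A fixed regularizer has to allow for the largest possible $w(I)$ at every $I$, and the total of these maxima can grow with the number of observations. The current weights have no such problem, since $\sum_Ix(I)w(I)=1$ at each step.

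Using the current weights makes the regularizer drift when the opponent moves. We handle the drift by giving both players the \emph{same} regularizer,
\begin{equation}\label{eq:R}
R(\mu,\nu)=\sum_{h=1}^H\lambda_h\,\E^{\mu,\nu}\big[\varphi(\mu(I_h))+\varphi(\nu(J_h))\big],
\qquad \varphi(p)=K(p)+\frac{K(p)^2}{L}.
\end{equation}
The drifts of the two players then add up to a telescoping sum and second-order terms. The weights at step $h$ depend only on earlier steps, so the second-order terms can be absorbed if earlier steps move more slowly. We take
\begin{equation}\label{eq:lambda}
\lambda_h=c_0(c_0L)^{H-h},\qquad \Lambda=L\lambda_1=(c_0L)^H,\qquad c_0=2^{27}.
\end{equation}
The quadratic term in $\varphi$ is what allows the ratio $\lambda_{h-1}/\lambda_h$ to be of order $L$ rather than $L^2$.

\paragraph{Proposed algorithm.} Player~1 keeps a vector $G^{(t)}$ of accumulated payoffs and plays
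\begin{equation}\label{eq:update}
\mu^{(t+1)}=\arg\max_\mu\Psi_t(\mu),\qquad
\Psi_t(\mu)=\langle G^{(t)},x\rangle+2V_\tau(\mu,\nu^{(t)})-R(\mu,\nu^{(t)}),
\end{equation}
where $\langle G,x\rangle=\sum_{I,a}G(I,a)x(I,a)$. Player~2 does the same with $-V_\tau$ in place of $V_\tau$. The maximizer is computed in one backward pass.

\begin{algo}\label{alg}
Start from uniform policies $\mu^{(0)},\nu^{(0)}$ and $G^{(0)}=0$. For $t=0,1,\dots$, player~1 performs the following steps. Player~2 simultaneously performs them with $-U^\top$ and $C_h^\top$.
\begin{enumerate}
\item Let $y$ be the plan of $\nu^{(t)}$. Obtain $Uy$ and, for each $h$,
\[
w=C_hy,\qquad e=C_h\big(y\,\Ent(\nu^{(t)})\big),\qquad f=C_h\big(y\,\varphi(\nu^{(t)})\big),
\]
where $\Ent$ and $\varphi$ are applied at each information state. For $I$ at step $h$, set
\[
r(I,a)=\mathbf 1\{h=H\}[Uy](I,a)-\tau e(I).
\]
\item For $h=H,\dots,1$ and each $I$ at step $h$, set
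\begin{align*}
Q(I,a)&=G^{(t)}(I,a)+2r(I,a)-\lambda_hf(I)+\textstyle\sum_{I'}W(I'),\\
W(I)&=\max_p\big\{\langle Q(I,\cdot),p\rangle-w(I)\big(\lambda_h\varphi(p)-2\tau\Ent(p)\big)\big\},
\end{align*}
where $I'$ ranges over the immediate successors of $(I,a)$. Let $\mu^{(t+1)}(I)$ be the maximizing $p$.
\item Set $G^{(t+1)}(I,a)=G^{(t)}(I,a)+r(I,a)-\tau w(I)\log\mu^{(t+1)}(a|I)$.
\end{enumerate}
\end{algo}

The maximizer in the second step is a softmax,
\begin{equation}\label{eq:softmax}
p(a)\propto\exp\Big(\frac{Q(I,a)}{\theta\,w(I)}\Big),\qquad \theta=2\tau+\lambda_h\Big(1+\frac{2K(p)}L\Big).
\end{equation}
Since $K(p)$ is nonincreasing in $\theta$, the temperature is the unique root of a monotone scalar equation.

\subsection{Dimension-free convergence guarantees}

Our main theorem covers the unregularized and the regularized game with the same parameters.

\begin{theorem}[Convergence of Algorithm~\ref{alg}]\label{thm:upper}
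The following hold in every $H$-step game with at most $A$ actions per information state.
\begin{itemize}
\item \textbf{Convergence to NE.} If $\tau=0$, the average $\bar\zeta^{(T)}$ of $\zeta^{(1)},\dots,\zeta^{(T)}$ satisfies
\begin{equation}\label{eq:ne}
\Gap(\bar\zeta^{(T)})\le\frac{27\Lambda}{T}.
\end{equation}
\item \textbf{Last-iterate linear convergence to QRE.} If $0<\tau\le1$, then for all $t\ge1$,
\begin{equation}\label{eq:linear}
\Dist_\tau(\zeta^{(t)})\le\frac{27\Lambda}{\tau}\Big(1-\frac{\tau}{67\Lambda}\Big)^t.
\end{equation}
\end{itemize}
\end{theorem}

We comment on the scope of the theorem.
\begin{itemize}
\item \textbf{Cost of an iteration.} An iteration uses one oracle round with $q=3$. For an explicitly given game, it takes a constant number of passes over the tree and one scalar equation per information state. For fixed $H$, the whole computation therefore takes $\mathrm{polylog}(A)/\epsilon$ passes.
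\item \textbf{Feedback.} Neither player receives the other's policy. Each does receive the aggregates $e$ and $f$, which is more than payoff feedback. The soft Q-functions of \cite{CWC} contain the opponent's entropy in the same way.
\item \textbf{Constants.} We have not optimized $c_0$. The bound improves on $S^H\log A/\epsilon$ when $S$ is large compared with $c_0\log A$.
\end{itemize}

\paragraph{Last-iterate convergence to approximate NE.} The quantity $\Dist_\tau$ gives little weight to parts of the game that the QRE rarely visits, while a deviating opponent may go there. A small amount of exploration closes this gap. In the \emph{$\eta$-explored game}, nature initially flags each player independently with probability $\eta$ and tells that player. A flagged player has only a dummy action, and nature makes its real moves uniformly at random. The oracle for this game is obtained by mixing in the uniform plan.

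\begin{corollary}\label{cor:last}
Let $0<\epsilon\le1$. Run Algorithm~\ref{alg} on the $(\epsilon/16)$-explored game with $\tau=\epsilon/(8HL)$. Then $\zeta^{(t)}$ is an $\epsilon$-NE of the original game for every $t\ge T$, where
\[
T=O\Big(\frac{HL\Lambda}{\epsilon}\Big(HL+\log\frac1\epsilon\Big)\Big).
\]
\end{corollary}

\section{The complexity of games with imperfect information}

The proofs for this section are in Appendix~\ref{app:lower}.

\subsection{A matching lower bound}

When the state is observed, dimension-free rates can be polynomial in the horizon \cite{CWC}. The next theorem shows that private information forces the exponential dependence in Theorem~\ref{thm:upper}. It places no limit on memory or computation, and it allows a central controller.

\begin{theorem}\label{thm:lower}
Let $H\ge1$, $A\ge(16H)^6$ and $0<\epsilon\le1/7$. Suppose a deterministic first-order method returns an $\epsilon$-NE within $T$ rounds in every $H$-step game with at most $A$ actions per information state. Then
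\[
T\ge\frac1{28\epsilon}\Big\lfloor\frac{\log A}{3\log(16H)}\Big\rfloor^H.
\]
\end{theorem}

For each fixed $H$, Theorems~\ref{thm:upper} and~\ref{thm:lower} determine the optimal number of rounds as $\Theta((\log A)^H/\epsilon)$.

The hard game contains a long chain of secret answers, and one oracle round reveals only the next answer in the chain. In one step of play, a player can answer $k\asymp\log A/\log(16H)$ questions at once. A $k$-ary search over $H$ steps can thus expose a mistake anywhere among $k^H$ positions. Subdividing each link of the chain gives the further factor $1/\epsilon$.

\subsection{Refereed games with constantly many rounds}

In an $H$-round \emph{refereed game} \cite{FK}, a probabilistic polynomial-time referee with private coins interacts with two competing provers. In each round it sends a private question to each prover and receives a private answer. At the end it accepts or rejects. The game decides a language if the minimax acceptance probability is at least $2/3$ on inputs in the language and at most $1/3$ on all other inputs.

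Such a game has exponentially many information states, but $\log A$ is polynomial in the input length. Theorem~\ref{thm:upper} therefore solves it in polynomially many parallel iterations.

\begin{corollary}\label{cor:pspace}
For every constant $H\ge1$, the languages decided by $H$-round refereed games are exactly those in $\mathsf{PSPACE}$.
\end{corollary}

\section{Conclusions}

Dimension-free rates and last-iterate linear convergence extend from matrix and Markov games to zero-sum games with imperfect information. The price is one factor of $\log A$ per step, and every deterministic first-order method must pay it.

Several questions remain. Can randomized methods do better? Can the same rate be reached from payoff feedback alone? What is the correct base of the exponential when $H$ grows, where our bounds differ by a factor of order $\log H$? Finally, it would be useful to know whether a shared regularizer with moderate constants speeds up practical solvers.

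\begin{thebibliography}{99}\small
\bibitem{BJKS} Z. Bar-Yossef, T. S. Jayram, R. Kumar and D. Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J. Comput. Syst. Sci.}, 2004.
\bibitem{Borodin} A. Borodin. On relating time and space to size and depth. \emph{SIAM J. Comput.}, 1977.
\bibitem{BJB} N. Burch, M. Johanson and M. Bowling. Solving imperfect information games using decomposition. \emph{AAAI}, 2014.
\bibitem{CWC} S. Cen, Y. Wei and Y. Chi. Fast policy extragradient methods for competitive games with entropy regularization. arXiv:2105.15186, 2021.
\bibitem{DK} J. Diakonikolas and G. Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.
\bibitem{FKF} Z. Fan, C. Kroer and G. Farina. On the optimality of dilated entropy and lower bounds for online learning in extensive-form games. \emph{NeurIPS}, 2024.
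\bibitem{FLLK} G. Farina, C.-W. Lee, H. Luo and C. Kroer. Kernelized multiplicative weights for 0/1-polyhedral games. \emph{ICML}, 2022.
\bibitem{FK} U. Feige and J. Kilian. Making games short. \emph{STOC}, 1997.
\bibitem{GW} G. Gutoski and X. Wu. Parallel approximation of min-max problems. \emph{Comput. Complexity}, 2013.
\bibitem{HGPS} S. Hoda, A. Gilpin, J. Pe\~na and T. Sandholm. Smoothing techniques for computing Nash equilibria of sequential games. \emph{Math. Oper. Res.}, 2010.
\bibitem{JT} A. Jambulapati and K. Tian. Revisiting area convexity: faster box-simplex games and spectrahedral generalizations. \emph{NeurIPS}, 2023.
\bibitem{KOS} I. Karmarkar, L. O'Carroll and A. Sidford. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347, 2026.
\bibitem{KS} G. Kornowski and O. Shamir. The oracle complexity of simplex-based matrix games. arXiv:2412.06990.
\bibitem{KWKS} C. Kroer, K. Waugh, F. K{\i}l{\i}n\c{c}-Karzan and T. Sandholm. Faster algorithms for extensive-form game solving via improved smoothing functions. \emph{Math. Program.}, 2020.
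\bibitem{LKL} C.-W. Lee, C. Kroer and H. Luo. Last-iterate convergence in extensive-form games. \emph{NeurIPS}, 2021.
\bibitem{LFO} M. Liu, G. Farina and A. Ozdaglar. A policy-gradient approach to solving imperfect-information games with best-iterate convergence. \emph{ICLR}, 2025.
\bibitem{LOYZ} M. Liu, A. Ozdaglar, T. Yu and K. Zhang. The power of regularization in solving extensive-form games. \emph{ICLR}, 2023.
\bibitem{MP} R. McKelvey and T. Palfrey. Quantal response equilibria for normal form games. \emph{Games Econ. Behav.}, 1995.
\bibitem{Perolat} J. Perolat et al. From Poincar\'e recurrence to convergence in imperfect information games: finding equilibrium via regularization. \emph{ICML}, 2021.
\bibitem{RS} A. Rakhlin and K. Sridharan. Optimization, learning, and games with predictable sequences. \emph{NeurIPS}, 2013.
\bibitem{Sherman} J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. \emph{STOC}, 2017.
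\bibitem{Sokota} S. Sokota et al. A unified approach to reinforcement learning, quantal response equilibria, and two-player zero-sum games. \emph{ICLR}, 2023.
\bibitem{SALS} V. Syrgkanis, A. Agarwal, H. Luo and R. Schapire. Fast convergence of regularized learning in games. \emph{NeurIPS}, 2015.
\bibitem{vS} B. von Stengel. Efficient computation of behavior strategies. \emph{Games Econ. Behav.}, 1996.
\bibitem{WF} W. Wu and C. Fang. Randomized matvec lower bounds for simplex-based matrix games. arXiv:2610.02095, 2026.
\bibitem{ZJBP} M. Zinkevich, M. Johanson, M. Bowling and C. Piccione. Regret minimization in games with incomplete information. \emph{NeurIPS}, 2007.
\end{thebibliography}

\appendix

\section{Analysis of the proposed method}\label{app:upper}

We first state four lemmas, whose proofs are in Appendix~\ref{app:aux}. Each also holds with the roles of the players exchanged. For distributions $p,q$ on the same action set, define
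\[
\delta(p,q)=\|\sqrt p-\sqrt q\|^2+\frac{(K(p)-K(q))^2}{L}.
\]
This is a squared Euclidean distance between embeddings of $p$ and $q$, so $\delta(p,p'')\le2\delta(p,p')+2\delta(p',p'')$.

\begin{lemma}\label{lem:local}
We have $\delta(p,q)\le3L$. Each $\chi\in\{\Ent,\varphi\}$ takes values in $[0,2L]$ and satisfies $(\chi(p)-\chi(q))^2\le9L\,\delta(p,q)$. If $q$ has full support, then
\[
\delta(p,q)\le D_\varphi(p,q)\le32L\,\KL pq.
\]
\end{lemma}

\begin{lemma}\label{lem:dp}
Let $\nu$ be fully mixed, let $\alpha,\beta\ge0$ with $\alpha+\beta\tau>0$, and let $\Psi(\mu)=\langle G,x\rangle+\beta V_\tau(\mu,\nu)-\alpha R(\mu,\nu)$. Then $\Psi$ has a unique maximizer $\mu^+$, which is fully mixed. For every $\mu$,
\[
\Psi(\mu^+)-\Psi(\mu)=\alpha\sum_h\lambda_h\E^{\mu,\nu}D_\varphi\big(\mu(I_h),\mu^+(I_h)\big)+\beta\tau\,\KL{\Pb^{\mu,\nu}}{\Pb^{\mu^+,\nu}}.
\]
For $(\alpha,\beta)=(1,2)$, the second step of Algorithm~\ref{alg} computes $\mu^+$.
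\end{lemma}

\begin{lemma}\label{lem:qre}
For $\tau>0$, the function $V_\tau$ has a unique saddle point. For every $\zeta=(\mu,\nu)$, it satisfies $V_\tau(\mu^\star_\tau,\nu)-V_\tau(\mu,\nu^\star_\tau)=\tau\Dist_\tau(\zeta)$.
\end{lemma}

The last lemma is the main estimate. Define the movement between two policies of player~1, measured under a pair $\zeta$, by
\[
\Delta^\zeta(\mu,\mu')=\sum_h\lambda_h\,\E^{\zeta}\,\delta\big(\mu(I_h),\mu'(I_h)\big),
\]
and define $\Delta^\zeta(\nu,\nu')$ in the same way. Given indexed policies and a function $F$ of policy pairs, write $F_{i,j}=F(\mu^{(i)},\nu^{(j)})$. A \emph{mixed difference} of $F$ is
\[
\Box F(i,i';j,j')=F_{i,j}-F_{i',j}-F_{i,j'}+F_{i',j'}.
\]

\begin{lemma}\label{lem:key}
Let $0\le\tau\le1$ and take any three policy pairs, indexed $1,2,3$. Call the nine pairs $(\mu^{(i)},\nu^{(j)})$ \emph{hybrids}. Call $(\mu^{(1)},\mu^{(2)})$, $(\mu^{(2)},\mu^{(3)})$, $(\nu^{(1)},\nu^{(2)})$ and $(\nu^{(2)},\nu^{(3)})$ \emph{edges}. Choose any hybrid $\zeta_e$ for each edge $e$, and let $\Gamma=\sum_e\Delta^{\zeta_e}(e)$. Then:
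\begin{enumerate}
\item[(i)] $\Delta^\zeta(e)\le2\Delta^{\zeta_e}(e)+\Gamma/48$ for every edge $e$ and every hybrid $\zeta$;
\item[(ii)] every mixed difference of $V_\tau$ or of $R$ with indices in $\{1,2,3\}$ has absolute value at most $\Gamma/48$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:upper}}

Write $V=V_\tau$. By Lemma~\ref{lem:dp}, all iterates are fully mixed. Fix an arbitrary comparison pair, give it the index $\circ$, and let $g_t=V_{\circ,t}-V_{t,\circ}$.

\paragraph{Step 1: an identity for each player.} For $t\ge1$, define
\begin{align*}
k_t(\mu)&=\KL{\Pb^{\mu,\nu^{(t-1)}}}{\Pb^{\mu^{(t)},\nu^{(t-1)}}},\\
B_t(\mu)&=\sum_h\lambda_h\E^{\mu,\nu^{(t-1)}}D_\varphi\big(\mu(I_h),\mu^{(t)}(I_h)\big)+\tau k_t(\mu).
\end{align*}
Let $k'_t(\nu)$ and $B'_t(\nu)$ be the corresponding quantities for player~2. Lemma~\ref{lem:dp} gives
\begin{equation}\label{eq:opt}
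\Psi_{t-1}(\mu^{(t)})-\Psi_{t-1}(\mu)=B_t(\mu)+\tau k_t(\mu).
\end{equation}
Cross-entropy is the sum of entropy and KL divergence, so the update of $G$ gives
\[
\langle G^{(t)}-G^{(t-1)},x\rangle=V(\mu,\nu^{(t-1)})+\tau k_t(\mu).
\]
Substituting both relations into \eqref{eq:update} yields
\[
\Psi_t(\mu)=\Psi_{t-1}(\mu^{(t)})-B_t(\mu)+V(\mu,\nu^{(t)})+(V-R)(\mu,\nu^{(t)})-(V-R)(\mu,\nu^{(t-1)}).
\]
Evaluate this at $\mu^{(t+1)}$ and at $\mu^{(\circ)}$, subtract, and apply \eqref{eq:opt} at time $t+1$. Doing the same for player~2, we obtain
\begin{align}
&(B_{t+1}+\tau k_{t+1}-B_t)(\mu^{(\circ)})+B_t(\mu^{(t+1)})\notag\\
&\hspace{8em}=V_{t+1,t}-V_{\circ,t}+\Box(V-R)(t+1,\circ;t,t-1),\label{eq:p1}\\
&(B'_{t+1}+\tau k'_{t+1}-B'_t)(\nu^{(\circ)})+B'_t(\nu^{(t+1)})\notag\\
&\hspace{8em}=V_{t,\circ}-V_{t,t+1}-\Box(V+R)(t,t-1;t+1,\circ).\label{eq:p2}
\end{align}

\paragraph{Step 2: cancellation of the drift.} Set
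\[
\cB_t=B_t(\mu^{(\circ)})+B_t'(\nu^{(\circ)}),\qquad
\kappa_t=k_t(\mu^{(\circ)})+k'_t(\nu^{(\circ)}),\qquad
N_t=B_t(\mu^{(t+1)})+B'_t(\nu^{(t+1)}),
\]
and
\begin{align*}
X_t&=\Box V(t,\circ;t,t-1)-\Box V(t,t-1;t,\circ)+\Box R(t-1,\circ;t-1,\circ),\\
E_t&=\Box(V-R)(t+1,t;t,t-1)-\Box(V+R)(t,t-1;t+1,t)-\Box R(t,t-1;t,t-1).
\end{align*}
Mixed differences are additive in each pair of indices. In \eqref{eq:p1} and \eqref{eq:p2}, we may therefore split $(t+1,\circ)$ into $(t+1,t)$ and $(t,\circ)$. Expanding the definitions also gives
\begin{align*}
&V_{t+1,t}-V_{\circ,t}+V_{t,\circ}-V_{t,t+1}\\
&\qquad=-g_{t+1}-\Box V(t+1,\circ;t+1,t)+\Box V(t+1,t;t+1,\circ),\\
&\Box R(t,\circ;t,t-1)+\Box R(t,t-1;t,\circ)\\
&\qquad=\Box R(t,\circ;t,\circ)-\Box R(t-1,\circ;t-1,\circ)+\Box R(t,t-1;t,t-1).
\end{align*}
The second relation is where it matters that the players share $R$. Adding \eqref{eq:p1} and \eqref{eq:p2} now gives, for $t\ge1$,
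\begin{equation}\label{eq:identity}
\cB_{t+1}+X_{t+1}+g_{t+1}+\tau\kappa_{t+1}+N_t=\cB_t+X_t+E_t.
\end{equation}

\paragraph{Step 3: a potential function.} Let
\[
M_t=\Delta^{\zeta^{(t)}}(\mu^{(t-1)},\mu^{(t)})+\Delta^{\zeta^{(t)}}(\nu^{(t-1)},\nu^{(t)}),\qquad
\cL_t=\cB_t+X_t+\tfrac18M_t.
\]
Apply Lemma~\ref{lem:key} to the indices $(t-1,t,t+1)$. Measure the edges from $t-1$ to $t$ under $\zeta^{(t)}$. Measure the edges from $t$ to $t+1$ under $(\mu^{(t+1)},\nu^{(t-1)})$ for player~1 and under $(\mu^{(t-1)},\nu^{(t+1)})$ for player~2. Since $\delta\le D_\varphi$, the last two movements sum to at most $N_t$, and $\Gamma\le M_t+N_t$. The lemma gives $E_t\le5\Gamma/48$ and $M_{t+1}\le2N_t+\Gamma/24$. Hence
\[
E_t+\tfrac14M_{t+1}\le\tfrac12N_t+\tfrac18(M_t+N_t)\le N_t+\tfrac18M_t.
\]
Together with \eqref{eq:identity}, this shows
\begin{equation}\label{eq:descent}
\cL_{t+1}+g_{t+1}+\tau\kappa_{t+1}+\tfrac18M_{t+1}\le\cL_t.
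\end{equation}

Next apply Lemma~\ref{lem:key} to $(t-1,t,\circ)$. Measure the first two edges as before, and the edges from $t$ to $\circ$ under $(\mu^{(\circ)},\nu^{(t-1)})$ and $(\mu^{(t-1)},\nu^{(\circ)})$. Now $\Gamma\le M_t+\cB_t$, so $|X_t|\le(M_t+\cB_t)/16$. Therefore
\begin{equation}\label{eq:sandwich}
0\le\cL_t\le2\cB_t+\tfrac14M_t.
\end{equation}

It remains to bound $\cL_1$. We have $\sum_h\lambda_h\le\frac54\lambda_1$, so $0\le R\le5\Lambda$ and $M_1\le8\Lambda$. The range of $V$ has length at most $1+2HL\le\Lambda/2$. The range of $\Psi_0$ thus has length at most $6\Lambda$, and \eqref{eq:opt} gives $\cB_1\le12\Lambda$. We conclude that
\begin{equation}\label{eq:init}
\cL_1\le26\Lambda\qquad\text{and}\qquad g_1\le\Lambda.
\end{equation}

\paragraph{Step 4: the two rates.} Let $\tau=0$. Summing \eqref{eq:descent} and using \eqref{eq:sandwich} and \eqref{eq:init} gives $\sum_{t=1}^Tg_t\le27\Lambda$ for every comparison pair. Since $V_0$ is bilinear in the plans, this proves \eqref{eq:ne}.

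Let $\tau>0$ and take the QRE as the comparison pair. By Lemma~\ref{lem:qre}, $g_t=\tau\Dist_\tau(\zeta^{(t)})\ge0$. Lemma~\ref{lem:local} and the chain rule for KL divergence give $\cB_t\le(32L\lambda_1+\tau)\kappa_t\le33\Lambda\kappa_t$. By \eqref{eq:sandwich},
\[
\cL_{t+1}\le\frac{66\Lambda}{\tau}\Big(\tau\kappa_{t+1}+\tfrac18M_{t+1}\Big).
\]
Hence \eqref{eq:descent} implies $\cL_{t+1}\le\gamma\cL_t$ with $\gamma=1-\tau/(67\Lambda)$. It also implies $g_{t+1}\le\cL_t$. For $t\ge2$ we get $g_t\le26\Lambda\gamma^{t-2}\le27\Lambda\gamma^t$, and the case $t=1$ follows from \eqref{eq:init}. This proves \eqref{eq:linear}.\qed

\subsection{Proof of Corollary~\ref{cor:last}}

Let $\eta=\epsilon/16$. Exploration changes the payoff of any policy pair by at most $2\eta$, and so changes its duality gap by at most $\epsilon/4$. From now on we work in the explored game. Since $|V_\tau-V_0|\le\tau HL$, the QRE has duality gap at most $2\tau HL=\epsilon/4$.

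Every entry of the uniform plan is at least $A^{-H}$, and player~1 follows that plan with probability $\eta$. The counterfactual reach of any information state of player~2 under an arbitrary $\mu$ is therefore at most $A^H/\eta$ times its reach under $\mu^\star_\tau$. By the chain rule,
\[
\KL{\Pb^{\mu,\nu^{(t)}}}{\Pb^{\mu,\nu^\star_\tau}}\le\frac{A^H}\eta\,\KL{\Pb^{\mu^\star_\tau,\nu^{(t)}}}{\Pb^{\zeta^\star_\tau}}.
\]
The same holds with the players exchanged. Pinsker's inequality then gives
\[
\Gap(\zeta^{(t)})\le\frac\epsilon4+2\sqrt{\frac{A^H}{\eta}\Dist_\tau(\zeta^{(t)})}.
\]
By \eqref{eq:linear}, the last term is at most $\epsilon/2$ once $t\ge\frac{67\Lambda}\tau\log\frac{432\Lambda A^H}{\tau\eta\epsilon^2}$. The claim follows because $\log\Lambda=O(HL)$.\qed

\section{Analysis for the complexity results}\label{app:lower}

\subsection{Proof of Theorem~\ref{thm:lower}}

Set
\[
F=16H,\qquad k=\Big\lfloor\frac{\log A}{3\log F}\Big\rfloor\ge2,\qquad n=k^H,\qquad \ell=\Big\lfloor\frac1{7\epsilon}\Big\rfloor\ge\frac1{14\epsilon}.
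\]
We show that a method with $T<(k-1)k^{H-1}\ell$ rounds fails on some game. This suffices, because $(k-1)k^{H-1}\ell\ge k^H/(28\epsilon)$.

Let $C$ be the matrix defined like $U$ with the payoff replaced by $1$. A product with $C_h$ can be simulated by a product with $C$: extend both players' information states by uniform play and sum over the continuations. We may thus assume that each round makes at most $q(H+1)$ queries on each side, all to $U$ or $C$.

\paragraph{Step 1: the core game.} Nature draws a uniform $j\in\{1,\dots,\ell\}$ and an independent fair bit $z$. Player~1 observes $j$, and player~2 observes $j'=j-z$. At each step both players observe a current interval, which starts as $[0,n]$. It is divided into $k$ equal pieces by $k-1$ integer \emph{cut points}. For each cut point $i$:
\begin{itemize}
\item player~1 names $a_i\in\Z_F$, and player~2 names $b_i\in\Z_F^2$;
\item nature sets $(\beta_i,\beta_i')=(0,0)$ if $b_i=0$, and otherwise draws $(\beta_i,\beta'_i)$ independently and uniformly from $\Z_F^2\setminus\{0\}$.
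\end{itemize}
The next interval is the piece that ends at the first cut point with $a_i\ne\beta_i$. If there is no such point, it is the last piece. At step $H$, the players also name $\hat a_{i,j}\in\Z_F$ and $\hat b_{i,j'}\in\Z_F$ for each of the $k$ pieces $[i-1,i]$.

Let $[i-1,i]$ be the interval left after step $H$. If $i=n$, the payoff is $1/2$. Otherwise, with $\beta_0'=0$, the payoff is
\[
u=\frac12+\frac{2z-1}2\,\mathbf 1\{\hat a_{i,j}=v\},\qquad
v=\begin{cases}\beta'_{i-1}&\text{if }j'=0,\\ \hat b_{i,j'}&\text{if }0<j'<\ell,\\ \beta'_i&\text{if }j'=\ell.\end{cases}
\]
Each player has at most $F^{3k}\le A$ actions per step.

Give the variables $a_i$ and $b_i$ the \emph{rank} $i\ell$. Give $\hat a_{i,j}$ the rank $(i-1)\ell+j$, and $\hat b_{i,j'}$ the rank $(i-1)\ell+j'$. Every equality test in the game then involves variables whose ranks differ by at most one. The only test against a constant involves $\hat a_{1,1}$, which has rank $1$.

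A row or column of $U$ is indexed by a player's observations and the values it names. We call a vector \emph{$t$-blind} if its entries do not depend on the values of variables of rank greater than $t$.

\paragraph{Step 2: a product advances by one rank.} We claim that multiplying a $t$-blind vector, $t\ge0$, by $U$, $C$ or their transposes gives a $(t+1)$-blind vector.

Fix $j$, $z$ and all the intervals, including the final one. This fixes which variables are named and which equality tests can be made. The corresponding contribution to $U$ or $C$ is the expectation of a fixed function of the test outcomes. Summing against a $t$-blind vector amounts to making the opponent's variables of rank greater than $t$ independent and uniform.

Suppose the opponent is player~2. If $b_i$ is uniform, then $\beta_i$ and $\beta_i'$ are independent and uniform. A variable of player~1 of rank greater than $t+1$ is therefore tested only against a uniform symbol that occurs in no other test. The outcome has probability $1/F$ and is independent of the other outcomes, whatever the value of that variable.

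Suppose the opponent is player~1. Each of its variables occurs in at most one test. A variable of player~2 of rank greater than $t+1$ affects only tests against uniform variables of player~1. These outcomes are again independent with probability $1/F$, whatever its value. This proves the claim.

\paragraph{Step 3: blind policies can be exploited.} The \emph{zero policy} always names $0$. If player~2 uses it, then $v=0$ and the actions and intervals are independent of $z$. The expected payoff is then $1/2$ against every policy of player~1.

Now let player~1 use the zero policy, and let player~2 use a policy whose plan is $T$-blind. Given any $j'$ with $0<j'<\ell$, the bit $z$ is fair and independent of the play. The cases $j'=0$ and $j'=\ell$ each have probability $1/(2\ell)$, and they force $z=1$ and $z=0$ respectively. Hence
\begin{equation}\label{eq:exploit}
V_0-\frac12=\frac1{4\ell}\Big(\Pb(i<n,\ \beta'_{i-1}=0\mid j'=0)-\Pb(i<n,\ \beta'_i=0\mid j'=\ell)\Big).
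\end{equation}

Call a play \emph{bad} if, at some step, the first cut point with $b\ne0$ has $\beta=0$ or $\beta'=0$. Given $j'$, this has probability at most $2H/(F+1)\le1/8$. In a play that is not bad, the left endpoint always has $\beta'=0$, and the right endpoint either is $n$ or has $\beta'\ne0$. Such a play also has $i<n$ if some cut point of the first step has $b\ne0$.

The last cut point of the first step has rank $(k-1)k^{H-1}\ell>T$. Its value $b$ is thus uniform, and is zero with probability $1/F^2$. It follows from \eqref{eq:exploit} that
\begin{equation}\label{eq:gain}
V_0-\frac12\ge\frac1{4\ell}\Big(1-\frac18-\frac1{F^2}-\frac18\Big)\ge\frac1{6\ell}.
\end{equation}

\paragraph{Step 4: hiding the zero policy.} A \emph{key} $\sigma$ assigns an additive shift to each variable of a player. It acts on core vectors by a permutation matrix $T_\sigma$. In the full game, each player also observes a private label $o$ at the start, drawn independently and uniformly from $\{1,\dots,M\}$. Nature draws an unobserved key from a law $p_o$, and shifts the player's values by that key before they enter the core game. Each player has its own family of laws. We use product laws $p_o=\bigotimes_tp_{o,t}$, where $p_{o,t}$ governs the shifts of rank $t$. The unused variable $\hat b_{1,0}$ of rank $0$ is not shifted.

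For a vector $y=(y_o)_o$ of player~2, define its \emph{effective vector} $\bar y=\frac1M\sum_o\E_{\sigma\sim p_o}T_\sigma y_o$. In the full game, the block of the product at label $o$ of player~1 is
\begin{equation}\label{eq:answer}
\frac1M\,\E_{\sigma\sim p_o}T_\sigma^{-1}U\bar y,
\end{equation}
where $U$ is the core matrix and $p_o$ now belongs to player~1. The same formula holds for $C$ and for the transposes. The effective vector of a plan is a core plan, and the expected payoff is $\bar x^\top U\bar y$.

We choose the laws while the method runs. Initially all $p_{o,t}$ with $t\ge1$ are uniform. When the method submits its queries for round $t$, the laws of ranks $t$ and above are still uniform, so the effective vectors are $(t-1)$-blind. We then fix $(p_{o,t})_o$ for each player, subject to keeping the effective vectors of all its queries so far unchanged.

These conditions are linear in $(p_{o,t})_o$, and the uniform laws satisfy them. Their number is at most some $D$ that depends on $q$ and the core game but not on $M$. Choose an extreme point of the resulting polytope. At most $D$ of its laws $p_{o,t}$ are not point masses. Otherwise we could move mass between two atoms at each of $D+1$ labels, in both directions, while keeping all $D$ conditions.

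We answer round $t$ by \eqref{eq:answer}. By Step~2, the answer depends only on the effective vectors and on the laws of rank at most $t$. Neither changes later, so every answer is correct for the final game.

\paragraph{Step 5: putting things together.} Treat the output plans as queries of round $T+1$. Their effective plans are $T$-blind. Fix the remaining ranks, up to $n\ell$, by the same procedure. Each player now has a deterministic key at all but $n\ell D$ labels. We take $M=100n\ell^2D$ at the outset. Each player then has a policy that acts as the zero policy with probability at least $1-1/(100\ell)$. By Step~3, the duality gap of the output is at least
\[
\Big(\frac12+\frac1{6\ell}-\frac1{100\ell}\Big)-\Big(\frac12+\frac1{100\ell}\Big)>\frac1{7\ell}\ge\epsilon.
\]
This completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:pspace}}

We use two known results. Every language in $\mathsf{PSPACE}$ has a one-round refereed game \cite{FK}. Conversely, a language decided by polynomial-space-uniform Boolean circuits of bounded fan-in and polynomial depth is in $\mathsf{PSPACE}$ \cite{Borodin}. It remains to build such circuits for an $H$-round refereed game. Below, $\poly$ denotes a polynomial in the input length.

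Pad all messages to the same length. Take the questions as observations, the answers as actions, and acceptance as the payoff. This gives an $H$-step game with $2^{\poly}$ histories and $\Lambda\le\poly$. Modify the referee so that, with probability $1/32$, it sends independent uniform questions and rejects. The value changes by at most $1/32$, and now $w(I)\ge2^{-\poly}$ for every $I$ and every opponent policy.

Run Algorithm~\ref{alg} with $\tau=0$ for $T=\lceil864\Lambda\rceil$ iterations. By \eqref{eq:ne}, $V_0(\bar\zeta^{(T)})$ is within $1/16$ of the original value. Computing it to accuracy $1/16$ decides the language.

The entries of $U$ and $C_h$ are sums over the referee's coins, so they can be computed in polynomial depth. The algorithm has $O(HT)$ layers. Each layer consists of sums of $2^{\poly}$ products, divisions by $\lambda_hw(I)$, or evaluations of the local map
\[
\xi\mapsto\big(p,\ v,\ \varphi(p)\big),\qquad v=\max_{p'}\{\langle\xi,p'\rangle-\varphi(p')\},
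\]
where $p$ is the maximizer. All numbers have magnitude at most $2^{\poly}$.

The function $\varphi$ is $1$-strongly convex in the $\ell_1$ norm. Hence $p$ and $v$ are $1$-Lipschitz in $\|\xi\|_\infty$, and $\varphi(p)=\langle\xi,p\rangle-v$ is $2^{\poly}$-Lipschitz on the relevant range. Every layer is therefore $2^{\poly}$-Lipschitz near the exact iterates, and so is their composition. Fixed-point arithmetic with polynomially many bits gives the required accuracy.

Finally, the local map is evaluated by polynomially many bisection steps on $\theta\in[\lambda_h,3\lambda_h]$ in \eqref{eq:softmax}. The difference between the two sides of that equation has slope at least $1$, so approximate evaluations suffice. Each evaluation, like each sum, has polynomial depth. The wiring is computable in polynomial space.\qed

\section{Proof of auxiliary lemmas}\label{app:aux}

\subsection{Proof of Lemma~\ref{lem:local}}

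The first two claims follow from $0\le K\le L$, $|\Ent(p)-\Ent(q)|=|K(p)-K(q)|$ and $|\varphi(p)-\varphi(q)|\le3|K(p)-K(q)|$. Since $D_K$ is the KL divergence, a direct calculation gives
\begin{equation}\label{eq:Dphi}
D_\varphi(p,q)=\Big(1+\frac{2K(q)}L\Big)\KL pq+\frac{(K(p)-K(q))^2}L.
\end{equation}
The inequality $\|\sqrt p-\sqrt q\|^2\le\KL pq$ then yields $\delta\le D_\varphi$.

For the upper bound, consider $v\mapsto-\sum_av_a^2\log v_a^2$ on the nonnegative part of the unit ball. With $r_a=v_a^2$, its gradient has squared norm
\[
4\sum_ar_a(1+\log r_a)^2\le4+4\sum_ar_a\log^2r_a.
\]
The terms with $r_a\ge A^{-2}$ contribute at most $4L^2$ to the last sum. The others contribute at most $2.2$ in total, because $\sqrt r\log^2r\le16/e^2<2.2$ on $(0,1]$. The squared norm is thus at most $29L^2$, and
\[
(K(p)-K(q))^2\le29L^2\|\sqrt p-\sqrt q\|^2\le29L^2\,\KL pq.
\]
Substituting into \eqref{eq:Dphi} finishes the proof.\qed

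\subsection{Proof of Lemma~\ref{lem:dp}}

Define $w,f,r$ from $\nu$ as in Algorithm~\ref{alg}. Since $\nu$ is fully mixed, $w(I)>0$. For $I$ at step $h$, let
\[
\chi_I=w(I)(\alpha\lambda_h\varphi-\beta\tau\Ent),\qquad
\widetilde G(I,a)=G(I,a)+\beta r(I,a)-\alpha\lambda_hf(I).
\]
By \eqref{eq:product},
\[
\Psi(\mu)=\sum_Ix(I)\big[\langle\widetilde G(I,\cdot),\mu(I)\rangle-\chi_I(\mu(I))\big].
\]
Define backward in time $Q(I,a)=\widetilde G(I,a)+\sum_{I'}W(I')$ and $W(I)=\max_p\{\langle Q(I,\cdot),p\rangle-\chi_I(p)\}$, with maximizer $\mu^+(I)$. The function $\chi_I$ is strictly convex and has infinite slope at the boundary. Hence $\mu^+(I)$ has full support, and first-order optimality gives
\[
W(I)-\langle Q(I,\cdot),\mu(I)\rangle+\chi_I(\mu(I))=D_{\chi_I}\big(\mu(I),\mu^+(I)\big).
\]
Multiply by $x(I)$ and sum over $I$. Each successor $I'$ of $(I,a)$ has $x(I')=x(I,a)$, so all terms $W(I')$ after the first step cancel. What remains is
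\[
\sum_{I\text{ at step }1}W(I)-\Psi(\mu)=\sum_Ix(I)\,D_{\chi_I}\big(\mu(I),\mu^+(I)\big).
\]
Taking $\mu=\mu^+$ identifies the first sum as $\Psi(\mu^+)$. The stated identity follows from $\Pb^{\mu,\nu}(I)=x(I)w(I)$ and the chain rule. If its right side vanishes, then $\mu=\mu^+$ by induction on the step.\qed

\subsection{Proof of Lemma~\ref{lem:qre}}

As a function of the plans, $V_\tau$ is continuous, concave in $x$ and convex in $y$, because $x(I)\Ent(x(I,\cdot)/x(I))$ is the perspective of a concave function. A saddle point exists by the minimax theorem.

Every saddle point is fully mixed, by induction on the step. If both policies are fully mixed before step $h$, then every information state at step $h$ has positive probability. As a function of the distribution at that state alone, the player's objective is affine plus a positive multiple of the entropy. Its maximizer has full support.

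Now apply Lemma~\ref{lem:dp} with $G=0$ and $(\alpha,\beta)=(0,1)$ to each player, and add the two identities. This gives the stated formula. The same lemma shows that the best response to each saddle-point policy is unique. Since saddle points form a product set, the saddle point is unique.\qed

\subsection{Proof of Lemma~\ref{lem:key}}

For a hybrid $\zeta$ and $1\le h\le H+1$, let $\psi_h^\zeta$ be the vector with entries $\sqrt{\Pb^\zeta(\omega_h)}$. For an edge $e$, let $\delta_{e,h}(\omega_h)$ be the value of $\delta$ between its two policies at the current information state. With maxima taken over hybrids, define
\[
m_h=\max_{\zeta,\zeta'}\|\psi_h^\zeta-\psi_h^{\zeta'}\|^2,\qquad
\sigma_h=\sum_e\max_\zeta\E^\zeta\delta_{e,h},\qquad
\Sigma=\sum_{h=1}^H\lambda_h\sigma_h.
\]
For any two hybrids $(\mu,\nu)$ and $(\mu',\nu')$, and any hybrid $\zeta$, the relaxed triangle inequality for $\delta$ gives
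\begin{equation}\label{eq:tri}
\E^\zeta\big[\delta(\mu(I_h),\mu'(I_h))+\delta(\nu(J_h),\nu'(J_h))\big]\le2\sigma_h.
\end{equation}

\paragraph{Step 1: the laws of the histories are close.} We have $m_1=0$. Let $P$ be nature's transition kernel after step $h$. For $\zeta=(\mu,\nu)$ and $\zeta'=(\mu',\nu')$,
\[
\psi^\zeta_{h+1}-\psi^{\zeta'}_{h+1}=(\psi_h^\zeta-\psi_h^{\zeta'})\sqrt{\mu'\nu'P}+\psi_h^\zeta\big(\sqrt{\mu\nu}-\sqrt{\mu'\nu'}\big)\sqrt P.
\]
The first term has squared norm at most $m_h$. Squared Hellinger distance is subadditive over product distributions, so by \eqref{eq:tri} the second has squared norm at most $2\sigma_h$. Thus $m_{h+1}\le2m_h+4\sigma_h$.

Let $Y=\sum_{h=1}^H\lambda_hm_{h+1}$. Since $\lambda_{h-1}=c_0L\lambda_h$, we have $\sum_{h=1}^H\lambda_hm_h\le Y/(c_0L)$. Hence $Y\le2Y/(c_0L)+4\Sigma$, which gives $Y\le8\Sigma$. Using also $\lambda_H=c_0$, we obtain
\begin{equation}\label{eq:m}
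L\sum_{h=1}^H\lambda_hm_h\le\frac{8\Sigma}{c_0},\qquad m_{H+1}\le\frac{8\Sigma}{c_0}.
\end{equation}

\paragraph{Step 2: change of measure.} The pointwise inequality $a^2\le2b^2+2(a-b)^2$ and the bound $\delta\le3L$ give
\[
\E^\zeta\delta_{e,h}\le2\E^{\zeta_e}\delta_{e,h}+6Lm_h.
\]
By \eqref{eq:m},
\begin{equation}\label{eq:transfer}
\sum_h\lambda_h\max_\zeta\E^\zeta\delta_{e,h}\le2\Delta^{\zeta_e}(e)+\frac{48\Sigma}{c_0}.
\end{equation}
Summing over the four edges gives $\Sigma\le2\Gamma+192\Sigma/c_0$, so $\Sigma\le4\Gamma$. Part (i) now follows from \eqref{eq:transfer}, because $192/c_0\le1/48$.

\paragraph{Step 3: mixed differences.} Fix $\mu,\mu',\nu,\nu'$ among the given policies, and drop the subscript $h$ from $\psi$. The product form \eqref{eq:product} gives the cut-and-paste identity $\psi^{\mu,\nu}\psi^{\mu',\nu'}=\psi^{\mu',\nu}\psi^{\mu,\nu'}$. The mixed difference of the laws of $\omega_h$ is therefore
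\[
\Box\Pb:=\Pb^{\mu,\nu}-\Pb^{\mu',\nu}-\Pb^{\mu,\nu'}+\Pb^{\mu',\nu'}
=(\psi^{\mu,\nu}-\psi^{\mu',\nu'})^2-(\psi^{\mu',\nu}-\psi^{\mu,\nu'})^2.
\]
For any function $\phi$ of $\omega_h$ with values in $[0,b]$, it follows that $|\langle\Box\Pb,\phi\rangle|\le b\,m_h$. In particular, by \eqref{eq:m}, the mixed difference of $\E[u]$ is at most $8\Sigma/c_0$ in absolute value.

Let $\chi\in\{\Ent,\varphi\}$, and put $\phi=\chi(\mu(I_h))$ and $\phi'=\chi(\mu'(I_h))$. The mixed difference of the map $(\mu,\nu)\mapsto\E^{\mu,\nu}\chi(\mu(I_h))$ equals
\[
\langle\Box\Pb,\phi\rangle+\big\langle\psi^{\mu',\nu'}-\psi^{\mu',\nu},\ (\psi^{\mu',\nu'}+\psi^{\mu',\nu})(\phi'-\phi)\big\rangle.
\]
The first term is at most $2Lm_h$ in absolute value. By Lemma~\ref{lem:local} and \eqref{eq:tri}, $\E^\zeta(\phi'-\phi)^2\le18L\sigma_h$ for every hybrid $\zeta$. The Cauchy--Schwarz inequality therefore bounds the second term by $2\sqrt{18Lm_h\sigma_h}\le9\sqrt{Lm_h\sigma_h}$. The same bounds hold for player~2.

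Sum these bounds over both players and all steps with weights $\lambda_h$. By \eqref{eq:m} and the Cauchy--Schwarz inequality, the total is at most
\[
2\sum_h\lambda_h\big(2Lm_h+9\sqrt{Lm_h\sigma_h}\big)\le\Big(\frac{32}{c_0}+\frac{51}{\sqrt{c_0}}\Big)\Sigma.
\]
This bounds $|\Box R|$. Since $\tau\le1\le\lambda_h$, it also bounds the entropy part of $|\Box V_\tau|$. Adding the payoff part and using $\Sigma\le4\Gamma$ and $c_0=2^{27}$, we conclude that
\[
\max\{|\Box R|,|\Box V_\tau|\}\le\Big(\frac{160}{c_0}+\frac{204}{\sqrt{c_0}}\Big)\Gamma\le\frac\Gamma{48}.
\]
This proves part (ii).\qed

\end{document}
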